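# Non-uniqueness for the infinity Poisson equation with a nonnegative source

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dirichlet problem for $\Delta_\infty w=f$ has a unique viscosity solution if $f>0$ or $f\equiv0$. Whether $f\ge 0$ suffices has been open. We show that it does not, in every dimension $n\ge3$, for both the normalized and the non-normalized operator. Our source is $C^\infty$ and vanishes at exactly one point. We also prove non-uniqueness for the normalized $p$-Poisson equation with a smooth source, for all $n\geq 2$ and all $p\in(1,\infty)\setminus\{2\}$.

## 1. Introduction

Let $B$ be the open unit ball of $\mathbb R^n$, and write
$$\Delta_\infty w=\langle D^2w\,Dw,Dw\rangle,\qquad \Delta^N_\infty w=\frac{\Delta_\infty w}{|Dw|^2},\qquad \Delta_p^Nw=\Delta w+(p-2)\Delta_\infty^Nw .$$
For $\mathcal L$ one of these operators, we consider viscosity solutions $w\in C(\overline B)$ of
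$$\mathcal Lw=f\ \text{ in }B,\qquad w=0\ \text{ on }\partial B. \tag{D}$$
The normalized equations describe tug-of-war games with a running cost proportional to $f$.

### Previous results

The following is known for the infinity Laplacians, on bounded domains with continuous data.

* Uniqueness holds if $f\equiv0$ (Jensen [J]).
* It holds if $f$ has a strict sign, and it can fail if $f$ changes sign. These results are due to Peres, Schramm, Sheffield and Wilson [PSSW] for $\Delta^N_\infty$ and to Lu and Wang [LW] for $\Delta_\infty$.
* For $\Delta_\infty^N$ and any bounded continuous $f$, uniqueness holds with source $f+c$ for all but countably many constants $c$. At each fixed step size, a finite difference version of the problem has a unique solution for every such $f\ge0$. Both results are due to Armstrong and Smart [AS].

The question of uniqueness for the differential equation with $f\ge0$ goes back to [PSSW]. It is recorded as open by Koch, Zhang and Zhou [KZZ] and, in 2025, by Fejne [F], who proved uniqueness for a nonlocal analogue.

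For $\Delta_p^N$ with $1<p<\infty$, uniqueness is known if $f\equiv0$ [JLM] or if $f$ has a strict sign (see [KMP]). The lack of a general uniqueness theory is noted in [CDDM]. I know of no earlier counterexample for finite $p$.

### New results

**Theorem 1.** *Let $n\ge3$ and let $\mathcal L=\Delta_\infty^N$ or $\mathcal L=\Delta_\infty$. There is $f\in C^\infty(\overline B)$ with*
$$f(0)=0,\qquad f>0\ \text{ on }\overline B\setminus\{0\},$$
*such that (D) has a continuum of solutions.*

*For $\mathcal L=\Delta^N_\infty$ the solutions are totally ordered. The map $w\mapsto w(0)$ is an isometry from the solution set, with the supremum norm, onto a nondegenerate compact interval.*

**Theorem 2.** *Let $n\ge2$, $1<p<\infty$, $p\ne2$ and $\mathcal L=\Delta_p^N$. There is $f\in C_c^\infty(B)$ such that (D) has a continuum of solutions. One of them belongs to $C_c^\infty(B)$.*

The source in Theorem 2 changes sign. We do not settle the case $f\ge 0$ for finite $p$, or for $p=\infty$ in the plane.

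### Method

Our proof of Proposition 3 uses the game-tree idea of Liu and Schikorra [LS]. They record both players' moves in a weighted binary tree and observe that a positive running cost bounds the total weight of the tree. In Section 2 we apply this to a tree steered by a subsolution and a supersolution together. This yields the description of the solution set in Theorem 1. In the counterexample, the cost is large on average but almost zero on thin radial corridors.

Section 3 constructs such a cost, and the verification is a direct computation. The construction borrows Aronsson's $|y|^{4/3}$ profile [A], oscillations on separated scales as in Nash [Na], and correctors from homogenization [E]. Non-uniqueness produced by fine oscillations also occurs in the linear examples of Nadirashvili [N] and Safonov [S].

### Conventions

A function $w$ is a subsolution, written $\mathcal Lw\ge f$, if $\mathcal L^*(D\phi,D^2\phi)\ge f$ at every local maximum of $w-\phi$ with $\phi\in C^2$. Here $\mathcal L^*$ is the upper semicontinuous envelope of the operator. Supersolutions are defined with minima and the lower envelope. We will use the following fact.

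$(\ast)$ *If $w(x)-w(x_0)=o(|x-x_0|^2)$ and $f(x_0)=0$, then both viscosity inequalities hold at $x_0$.*

Indeed, a test function at $x_0$ has zero gradient and a semidefinite Hessian of the appropriate sign.

Throughout, $r=|x|$ and $e_r=x/|x|$.

## 2. Game trees and touching pairs

The next statement also follows from the known comparison principle for $f>0$. We give a tree proof.

**Proposition 3.** *Let $f,u,v\in C(\overline B)$, with $f\ge0$ and $\Delta_\infty^Nu\ge f\ge\Delta^N_\infty v$ in $B$. Then $u-v$ attains its maximum on $\partial B\cup\{f=0\}$.*

*Proof.* Put $u^\varepsilon(x)=\max_{\overline B_\varepsilon(x)}u$ and $v_\varepsilon(x)=\min_{\overline B_\varepsilon(x)}v$. Let $\omega$ be the modulus of continuity of $f$ at distance $2\varepsilon$. By [AS, Proposition 5.3], for $|x|<1-2\varepsilon$,
$$\begin{aligned}
\max_{\overline B_\varepsilon(x)}u^\varepsilon+\min_{\overline B_\varepsilon(x)}u^\varepsilon-2u^\varepsilon(x)&\ge\varepsilon^2(f(x)-\omega),\\
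\max_{\overline B_\varepsilon(x)}v_\varepsilon+\min_{\overline B_\varepsilon(x)}v_\varepsilon-2v_\varepsilon(x)&\le\varepsilon^2(f(x)+\omega).
\end{aligned}$$
Fix $\delta>0$ and $x\in O:=\{f>\delta\}\cap B_{1-\delta}$. Take $\varepsilon<\delta/2$ so small that $\omega\le\delta/2$.

Grow a binary tree $(x_t)$ with root $x$. A node $x_t\in O$ has two children in $\overline B_\varepsilon(x_t)$: a maximizer of $u^\varepsilon$ and a minimizer of $v_\varepsilon$. Nodes outside $O$ are leaves. Give a node of depth $|t|$ the weight $2^{-|t|}$, and truncate the tree at depth $k$. The leaves then have total weight one. Summing the inequalities above gives
$$\sum_{\rm leaves}2^{-|t|}u^\varepsilon(x_t)-u^\varepsilon(x)\ge\frac{\varepsilon^2}2\sum_{\rm interior}2^{-|t|}\big(f(x_t)-\omega\big),\tag{2.1}$$
$$\sum_{\rm leaves}2^{-|t|}v_\varepsilon(x_t)-v_\varepsilon(x)\le\frac{\varepsilon^2}2\sum_{\rm interior}2^{-|t|}\big(f(x_t)+\omega\big).\tag{2.2}$$

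By (2.1), the total interior weight $m_k$ satisfies $\varepsilon^2m_k\le4\operatorname{osc}u/\delta$. The weight of the nodes of depth $j$ lying in $O$ is nonincreasing in $j$. Hence the leaves in $O$ have weight at most $m_k/k$, which tends to zero.

Subtract (2.2) from (2.1). The error term is $\varepsilon^2\omega m_k\le 4\omega\operatorname{osc}u/\delta$. Letting $k\to\infty$ and then $\varepsilon\to0$, we obtain $(u-v)(x)\le\max_{\overline B\setminus O}(u-v)$. Finally let $\delta\to0$. ∎

**Interpretation.** We will construct nearly equal functions $u,v$, flat at the origin, with $\Delta_\infty^Nu\ge f$ and $\Delta_\infty^Nv\le\kappa f$ for some $\kappa<1$. For $\lambda$ slightly larger than $1$, the supersolution $\lambda v$ then touches $u$ from above at the origin. For such a pair, (2.1) and (2.2), the latter with $\kappa f$, say that the tree collects almost no cost. Yet $f$ must be large enough to flatten $u$. Our $f$ is almost zero on thin radial corridors. The tree average of $u-v$ increases with depth, and $u-v$ is largest, on each sphere, in those corridors.

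The next lemma turns a touching pair into many solutions.

**Lemma 4.** *Let $f\in C^\infty(\overline B)$ with $f(0)=0$. Assume $f\ge0$ if $\mathcal L$ is $\Delta_\infty$ or $\Delta_\infty^N$. Let $u,v\in C(\overline B)$ satisfy*
$$\mathcal Lu\ge f\ge\mathcal Lv,\qquad u\le v,\qquad u(0)=v(0)=0.$$
*If $\max_{\partial B}u<t<\min_{\partial B}v$, then (D) has a solution with $w(0)=-t$.*

*Proof.* Let $q=K(1-|x|^2)$. For large $K$ we have $\mathcal Lq\le f\le\mathcal L(-q)$. For $\mathcal L=\Delta_\infty$ this uses $0\le f\le C|x|^2$. Enlarging $K$, we also have $u-t\le q$ and $-q\le v-t$. Thus
$$\underline w=\max(u-t,-q)\ \le\ \overline w=\min(v-t,q)$$
are a subsolution and a supersolution. Both vanish on $\partial B$ and equal $-t$ at the origin.

For $\delta>0$, the equation
$$\mathcal Lw=f+\delta(w-\underline w)$$
is strictly monotone in $w$. It satisfies comparison by the standard doubling argument with penalty $j|x-y|^4$ [CIL, §§3, 9]. At a maximum with $x\ne y$ the gradients are equal and nonzero. At a maximum with $x=y$ both test functions have zero gradient and Hessian. Perron's method therefore gives a continuous solution $w_\delta$ with $\underline w\le w_\delta\le\overline w$.

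The family $(w_\delta)_{\delta\le1}$ is locally equicontinuous. For $\Delta_p^N$ this is the Krylov–Safonov estimate [CC, Proposition 4.10]. In the other cases $w_\delta$ is infinity subharmonic, so its local Lipschitz constants are controlled by its oscillation [CEG]. A subsequential limit as $\delta\to0$ solves $\mathcal Lw=f$ and lies between $\underline w$ and $\overline w$. ∎

## 3. The construction in one shell

Let $n\ge3$ and $\mathcal R=\{1<|x|<2\}$. Fix $b\in C_c^\infty((1,2))$ with $b\ge0$ and $b\not\equiv0$. Set $a(r)=b(r)^3/r^4$.

**Proposition 5.** *There are $\kappa\in(0,1)$ and constants $C_m$ with the following property. For every $L\ge2$ there exist $P,Q\in C^1(\mathcal R)$ and $0\le F\in C_c^\infty(\mathcal R)$ such that:*

*(a) $P-r$ and $Q-r$ have compact support in $\mathcal R$ and $C^1$ norm at most $L^{-5}$;*

*(b) $\|F\|_{C^m}\le L^{C_m}$ for all $m\geq 0$;*

*(c) in the viscosity sense,*
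$$L^3a+\Delta_\infty^NP\ge F-\frac1L,\qquad L^3a+\Delta_\infty^NQ\le\kappa F+\frac1L .$$

*Proof.* We use a parameter $\varepsilon\le 1/L$, with $1/\varepsilon$ an even integer, which is chosen last. In this proof, $O(\varepsilon^s)$ denotes a quantity bounded by $L^C\varepsilon^s$. All constants are independent of $L$, $\varepsilon$ and the point $x$.

**Step 1. Periodic profiles.** Fix a smooth, even, $2\pi$-periodic function $G$ of mean $1$ that vanishes on $[0,1]$ and is nondecreasing on $[0,\pi]$. Then $G\ge0$ and $G(\pi)>1$. For a small $\tau>0$, to be fixed in Step 3, put
$$g_1(y)=\int_0^y(G-1),\qquad g_2=g_1+\tau G^2\sin y,\qquad E=2G'\sin y+G\cos y .$$
The functions $g_i$ are odd and periodic, and
$$1+g_1'=G,\qquad 1+g_2'=G(1+\tau E).$$

On $[0,\pi]$ the function $g_1$ is convex, vanishes at both ends, and has $g_1(1)=-1$. Hence there is $c>0$ such that $g_1,g_2\le-c\sin y$ on $[0,\pi]$ for all small $\tau$. Using the real cube root, define
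$$\Phi_i(y)=\int_0^y(3g_i)^{1/3}.$$
Each $\Phi_i$ is periodic and $C^1$, and $\Phi_i'$ vanishes exactly on $\pi\mathbb Z$. Off $\pi\mathbb Z$ it is smooth and satisfies $(\Phi_i')^2\Phi_i''=g_i'$.

Since $E(\pi)=-G(\pi)<-1$, we can fix a smooth $2\pi$-periodic function $\chi_1$ with values in $[0,1]$ such that
$$\chi_1=0\text{ near }\pi,\qquad E\le-1\text{ wherever }\chi_1<1. \tag{3.1}$$
Choose $y_0>0$ so that $\chi_1G=0$ within distance $2y_0$ of $\pi\mathbb Z$. Put $M=1+\max|E|$.

**Step 2. Corridors.** Write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{n-2}$, with $|x'|=r\sin\theta$, $|x''|=r\cos\theta$ and $0\le\theta\le\pi/2$. Let $e_\theta=rD\theta$, and let $\sigma$ be the polar angle of $x'$. Set
$$y=\theta/\varepsilon^3,\qquad \Gamma=L^3a(r)G(y),$$
$$P_0=r+\varepsilon^4Lb(r)\Phi_1(y),\qquad Q_0=r+\varepsilon^4Lb(r)\Phi_2(y).$$
Where $x'=0$ or $x''=0$ we have $y\in2\pi\mathbb Z$. It follows that $\Gamma\in C_c^\infty(\mathcal R)$ and $P_0,Q_0\in C^1(\mathcal R)$. Both $P_0$ and $Q_0$ are smooth off $\Sigma=\{y\in\pi\mathbb Z\}$. We have
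$$DP_0=(1+\varepsilon^4Lb'\Phi_1)\,e_r+\varepsilon\frac{Lb}{r}\Phi_1'\,e_\theta,\tag{3.2}$$
and the same formula holds for $Q_0$ with $\Phi_2$.

For a function $w(r,\theta)$,
$$\Delta_\infty w=w_r^2w_{rr}+\frac{2w_rw_\theta w_{r\theta}}{r^2}-\frac{w_rw_\theta^2}{r^3}+\frac{w_\theta^2w_{\theta\theta}}{r^4}.$$
For $P_0$ and $Q_0$ the first three terms are $O(\varepsilon^2)$ and the last equals $L^3a\,g_i'$. Thus, uniformly off $\Sigma$,
$$L^3a+\Delta_\infty P_0=\Gamma+O(\varepsilon^2),\qquad L^3a+\Delta_\infty Q_0=\Gamma(1+\tau E)+O(\varepsilon^2).\tag{3.3}$$
The corridors are the regions where $G(y)=0$. It remains to lower the second expression relative to the first where $E>-1$.

**Step 3. Phases almost constant along $DQ_0$.** For integers $0\le j<1/(2\varepsilon^3)$, consider the bands
$$\mathcal B_j=\{x\in\mathcal R:\ j\pi+y_0<y<(j+1)\pi-y_0\}.$$
On $\mathcal B_j$ we have $|x'|\asymp(j+1)\varepsilon^3$, $|x''|\ge c\varepsilon^3$ and $|\Phi_2'|\asymp1$. These bounds are uniform in $j$ and in small $\tau$. Define on $\mathcal B_j$
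$$\xi=\varepsilon^3\int_{(j+1/2)\pi}^y\frac{ds}{\Phi_2'(s)}-\varepsilon L\int_1^r\frac{b(s)}{s^2}\,ds,\qquad \zeta=(j+1)\varepsilon^3\sigma .$$
Then
$$D\xi=\frac{e_\theta}{r\Phi_2'}-\varepsilon\frac{Lb}{r^2}e_r,\qquad D\zeta\perp e_r,e_\theta,\qquad |D\xi|\asymp|D\zeta|\asymp1 .$$
By (3.2), $D\zeta$ is orthogonal to $DP_0$ and $DQ_0$, while
$$\langle DQ_0,D\xi\rangle=O(\varepsilon^5),\qquad \langle DP_0,D\xi\rangle=\varepsilon d+O(\varepsilon^5),\qquad d:=\frac{Lb}{r^2}\Big(\frac{\Phi_1'}{\Phi_2'}-1\Big).\tag{3.4}$$

Introduce three fast phases and their normalized gradients:
$$s_1=\frac{\xi}{\varepsilon^{12}},\qquad s_2=\frac{\sqrt2\,\xi+\zeta}{\varepsilon^{12}},\qquad s_3=-s_1-s_2,\qquad w_i=\varepsilon^{12}Ds_i .$$
The phases are well defined modulo $2\pi$ because $(j+1)\varepsilon^{-9}$ is an integer. Set
$$H=\sum_{i=1}^3\cos s_i\Big(\sum_{l=1}^3\langle w_i,w_l\rangle\sin s_l\Big)^2 .$$

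With the $w_i$ frozen, $H$ is an even trigonometric polynomial in $(s_1,s_2)$. The mean of $\cos s_i\sin s_l\sin s_m$ is $-1/4$ if $i,l,m$ are distinct, and zero otherwise. Write $c_{il}=\langle w_i,w_l\rangle$. Since $w_1+w_2+w_3=0$, the mean of $H$ is
$$-\tfrac12(c_{12}c_{13}+c_{12}c_{23}+c_{13}c_{23})=-\tfrac12(c_{11}c_{22}-c_{12}^2)=-J,\qquad J:=\tfrac12|D\xi|^2|D\zeta|^2 .$$
The assumption $n\ge3$ is used here: $J>0$ requires two independent directions almost orthogonal to $DQ_0$.

We can now write
$$H+J=\sum_{k\in\mathcal K}H_k\cos(k_1s_1+k_2s_2),\tag{3.5}$$
where $\mathcal K\subset\mathbb Z^2\setminus\{0\}$ is a fixed finite set and each $H_k$ is a fixed polynomial in the $c_{il}$. Since $J\asymp1$, there is $C_*\ge1$, independent also of $\tau$, with $|H+J|\le C_*J$. Fix $\tau$ small enough for Step 1 and such that
$$\tau MC_*\le\tfrac12 .$$

**Step 4. The source.** Call a function $X$ on the bands *slow* if $D^mX=O(\varepsilon^{-3m})$ for each $m\ge0$, with the exponent of $L$ allowed to depend on $m$. The bounds on $|x'|$ and $|x''|$ show that $\Phi_i(y)$, $\Gamma$, $w_i$, $J$, $H_k$ and $d$ are slow. Sums and products of slow functions are slow. So are $1/X$ and $X^{1/3}$ on a set where $X$ is slow and $|X|\ge L^{-C}$.

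Fix a smooth $\chi_2:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Put
$$\chi=\chi_1(y)\chi_2(L\Gamma),\qquad \alpha=\chi\Big(\frac{\tau M\Gamma}{J}\Big)^{1/3},\qquad \beta_k=\frac{\alpha^3H_k}{(k_1+\sqrt2k_2)^2d^2}.$$
Note that $k_1+\sqrt2k_2\neq0$ for $k\in\mathcal K$.

The support of $\chi$ is a compact subset of the union of the bands. On it $\Gamma\ge1/(4L)$, so $b,G\ge L^{-C}$. Since
$$(\Phi_2')^3-(\Phi_1')^3=3\tau G^2\sin y,$$
we also have $|d|\ge L^{-C}$ there. Hence $\alpha$ and $\beta_k$, extended by zero, are smooth and slow. Define
$$F=\Gamma+\alpha^3(H+J)\in C_c^\infty(\mathcal R).$$
Because $\alpha^3J=\tau M\Gamma\chi^3$, our choice of $\tau$ gives
$$\tfrac12\Gamma\le F\le\tfrac32\Gamma,\qquad D^mF=O(\varepsilon^{-12m}).\tag{3.6}$$

**Step 5. The perturbations.** Set
$$Q=Q_0+W,\qquad W=-\varepsilon^{16}\alpha\sum_{i=1}^3\cos s_i,$$
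$$P=P_0+Z,\qquad Z=-\varepsilon^{22}\sum_{k\in\mathcal K}\beta_k\cos(k_1s_1+k_2s_2).$$
Both perturbations are supported in the bands, where $D^2P_0$ and $D^2Q_0$ are $O(\varepsilon^{-2})$.

Differentiating a phase costs $\varepsilon^{-12}$, and differentiating a slow function costs $\varepsilon^{-3}$. Therefore
$$DW=\varepsilon^4\alpha\sum_l\sin s_l\,w_l+O(\varepsilon^{13}),\qquad D^2W=\varepsilon^{-8}\alpha\sum_i\cos s_i\,w_i\otimes w_i+O(\varepsilon).$$
By (3.4),
$$\langle DQ,w_i\rangle=\varepsilon^4\alpha\sum_l\langle w_i,w_l\rangle\sin s_l+O(\varepsilon^5).$$
Thus $\langle D^2W\,DQ,DQ\rangle=\alpha^3H+O(\varepsilon)$. Also $\langle D^2Q_0\,DQ,DQ\rangle=\Delta_\infty Q_0+O(\varepsilon^2)$. Adding these gives
$$\Delta_\infty Q=\Delta_\infty Q_0+\alpha^3H+O(\varepsilon).\tag{3.7}$$

For $P$, put $z_k=k_1w_1+k_2w_2=(k_1+\sqrt2k_2)D\xi+k_2D\zeta$. Then $DZ=O(\varepsilon^{10})$ and
$$D^2Z=\varepsilon^{-2}\sum_k\beta_k\cos(k_1s_1+k_2s_2)\,z_k\otimes z_k+O(\varepsilon^7).$$
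By (3.4), $\langle DP,z_k\rangle=\varepsilon(k_1+\sqrt2k_2)d+O(\varepsilon^5)$. The definition of $\beta_k$ and (3.5) now give
$$\Delta_\infty P=\Delta_\infty P_0+\alpha^3(H+J)+O(\varepsilon^4).\tag{3.8}$$
So $P$ reproduces the oscillating part of (3.7) without its negative mean.

**Step 6. The inequalities off $\Sigma$.** We have $|DP|,|DQ|=1+O(\varepsilon)$ and $\Delta_\infty P,\Delta_\infty Q=O(1)$. Hence (3.3), (3.7) and (3.8) yield
$$L^3a+\Delta^N_\infty P=F+O(\varepsilon),\qquad L^3a+\Delta_\infty^NQ=F+\tau\Gamma(E-M\chi^3)+O(\varepsilon).$$

If $\Gamma\ge1/(2L)$, then $\chi=\chi_1$, and $E-M\chi^3\le-1$ by (3.1) and the choice of $M$. If $\Gamma<1/(2L)$, we use $E-M\chi^3\le M-1$ and $\tau M\le1$. In both cases,
$$\tau\Gamma(E-M\chi^3)\le-\tau\Gamma+\frac1{2L}\le-\frac\tau2F+\frac1{2L}.$$

Put $\kappa=1-\tau/2$. Choose $1/\varepsilon$ to be an even integer in $[L^N,2L^N]$, with $N$ a sufficiently large constant. Then the two errors $O(\varepsilon)$ are at most $1/(2L)$ in absolute value, so (c) holds classically off $\Sigma$. Statement (a) holds because $P-r$ and $Q-r$ are $O(\varepsilon)$ in $C^1$. Statement (b) follows from (3.6).

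**Step 7. The inequalities on $\Sigma$.** Suppose $P-\phi$ has a local maximum at $x_0\in\Sigma$, with $\phi\in C^2$. We may assume the maximum is strict. Near $x_0$, the function $P=P_0$ depends only on $|x'|$ and $|x''|$.

Choose a plane $\Pi\ni x_0$ spanned by a unit vector of $\mathbb R^2\times\{0\}$ and a unit vector of $\{0\}\times\mathbb R^{n-2}$. Near $x_0$, we have $DP\in\Pi$ at points of $\Pi$, and $\Sigma\cap\Pi$ coincides with the line $\mathbb Rx_0$. Let $\ell$ be a nonzero linear function on $\Pi$ vanishing on that line.

For small $\delta>0$, the restriction of $P-\phi+\delta|\ell|$ to $\Pi$ has a local maximum at a point $x_\delta$, with $x_\delta\to x_0$ as $\delta\to0$. Since $P-\phi$ is $C^1$, this point is not on the line. So $P$ is smooth near $x_\delta$, and $D^2P(x_\delta)\le D^2\phi(x_\delta)$ as quadratic forms on $\Pi$. With $\nu_\delta=DP(x_\delta)/|DP(x_\delta)|\in\Pi$, we get
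$$\langle D^2\phi(x_\delta)\nu_\delta,\nu_\delta\rangle\ge\Delta_\infty^NP(x_\delta)\ge(F-L^3a)(x_\delta)-\frac1L .$$
Let $\delta\to0$ and use $DP(x_0)=D\phi(x_0)\ne0$. This proves the inequality for $P$ at $x_0$. The proof for $Q$ is the same, using minima of $Q-\phi-\delta|\ell|$. ∎

## 4. Proof of Theorem 1

**A flat radial profile.** For $2^{-k}\le r\le2^{1-k}$ and $k\ge1$, define
$$A(r)=2^{4k}a(2^kr),\qquad S(r)=\exp\Big(-\int_r^1A\Big).$$
These functions are smooth on $(0,1]$, and $S'=AS$. For $r\le1/2$,
$$|A^{(m)}(r)|\le C_mr^{-4-m},\qquad S(r)\le e^{-c/r^3}.\tag{4.1}$$
The second bound holds because the $k$-th interval contributes $2^{3k}\int a$ to the integral.

In this section $O(\cdot)$ and $o(\cdot)$ have their usual meaning as $r\to0$. Put $I(r)=\int_0^rS$. By (4.1), $S(s)\asymp S(r)$ for $|s-r|\le r^4$, and so $I(r)\ge cr^4S(r)$. Consequently
$$\frac{S(s)}{S(r)}=1+O(r^2),\qquad \frac{I(s)}{I(r)}=1+O(r^2)\qquad\text{for }|s-r|\le r^6.\tag{4.2}$$

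**Gluing the shells.** Let $P_k,Q_k,F_k$ be given by Proposition 5 with $L=2^k$. On the shell $2^{-k}<r<2^{1-k}$ set
$$\mathbf P(x)=2^{-k}P_k(2^kx),\qquad \mathbf Q(x)=2^{-k}Q_k(2^kx),\qquad \mathbf F(x)=2^kF_k(2^kx).$$
Near the spheres $r=2^{-k}$ we have $\mathbf P=\mathbf Q=r$ and $\mathbf F=A=0$. Hence $\mathbf P,\mathbf Q$ extend to $C^1$ functions on $B\setminus\{0\}$, and $\mathbf F$ extends to a smooth nonnegative function there. Proposition 5 gives
$$A+\Delta_\infty^N\mathbf P\ge\mathbf F-1,\qquad A+\Delta_\infty^N\mathbf Q\le\kappa\mathbf F+1,\tag{4.3}$$
$$|\mathbf P-r|,\,|\mathbf Q-r|\le r^6,\qquad |D\mathbf P-e_r|,\,|D\mathbf Q-e_r|\le r^5 .\tag{4.4}$$
Also, each derivative of $\mathbf F$ grows at most like a power of $1/r$.

**The touching pair.** Near the origin define
$$u=U(\mathbf P),\quad v=V(\mathbf Q),\qquad U(r)=\int_0^re^{3s}S(s)\,ds,\quad V(r)=\int_0^re^{-2s}S(s)\,ds,$$
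with $u(0)=v(0)=0$. Since $U''=(A+3)U'$, the chain rule reads
$$\Delta_\infty^Nu=U'(\mathbf P)\Big[(A(\mathbf P)+3)|D\mathbf P|^2+\Delta_\infty^N\mathbf P\Big].$$
It applies to viscosity inequalities, because $U$ is smooth with $U'>0$ on $(0,1)$, and a test function for $\mathbf P$ has gradient $D\mathbf P$ at the contact point. The formula for $v$ is the same with $A-2$ in place of $A+3$.

By (4.1) and (4.4), $(A(\mathbf P)+3)|D\mathbf P|^2=A(r)+3+O(r)$, and similarly for $\mathbf Q$. So for small $r>0$, (4.3) gives
$$\Delta_\infty^Nu\ge U'(\mathbf P)(\mathbf F+1),\qquad \Delta_\infty^Nv\le\kappa V'(\mathbf Q)\mathbf F.\tag{4.5}$$
By (4.2) and (4.4),
$$U'(\mathbf P),\ V'(\mathbf Q),\ |Du|,\ |Dv|=(1+o(1))S(r),\qquad u,\ v=(1+o(1))I(r).\tag{4.6}$$

Write $\mathcal Lw=|Dw|^\gamma\Delta_\infty^Nw$ with $\gamma\in\{0,2\}$. Choose $\lambda>1$ and $\mu$ with $\lambda^3\kappa<\mu<1$, and define
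$$f=\mu\,S(r)^{1+\gamma}(\mathbf F+1),\qquad f(0)=0 .$$
This function is positive away from $0$. By (4.1), each of its derivatives is bounded by a power of $1/r$ times $e^{-c/r^3}$. Hence $f$ is $C^\infty$ across the origin.

By (4.5) and (4.6), there is $\rho>0$ such that
$$\mathcal Lu\ge f\ge\mathcal L(\lambda v)\quad\text{and}\quad u<\lambda v\qquad\text{for }0<r\le\rho,$$
and $\max_{\partial B_\rho}u<\min_{\partial B_\rho}\lambda v$. The differential inequalities also hold at the origin by $(\ast)$. Rescale $B_\rho$ to $B$, replacing $f$ by $\rho^{2+\gamma}f(\rho\,\cdot)$. Lemma 4, applied to $u$ and $\lambda v$, gives a continuum of solutions.

**The solution set for $\Delta^N_\infty$.** For any two solutions, Proposition 3 gives
$$\max_{\overline B}(w-\tilde w)=\max\{0,\ w(0)-\tilde w(0)\}.$$
So the solutions are totally ordered, and $w\mapsto w(0)$ is an isometry. By [AS] there are a minimal solution $w_-$ and a maximal solution $w_+$, and we have shown that they differ. The last identity gives $w_+-w_+(0)\le w_--w_-(0)$. Lemma 4, applied to this pair, shows that every value in $(w_-(0),w_+(0))$ is attained at the origin by a solution. ∎

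## 5. Proof of Theorem 2

When the source may change sign, no corridors are needed. We take $u$ to be a field of tiny bumps whose source has a positive local mean. A function with a much larger gradient responds only to that mean.

**A bump and its corrector.** Let $\psi(y)=\Psi(|y|)$ be a nonzero function in $C_c^\infty(B_{1/2})$, with $\Psi$ monotone and constant near $0$. Set
$$h=\Delta\psi+(p-2)\Psi''(|y|)\in C_c^\infty(B_{1/2}).$$
Where $D\psi\ne0$ we have $\Delta_p^N\psi=h$. Where $D\psi=0$, monotonicity forces $D^2\psi=0$ and $h=0$. By $(\ast)$, $\Delta_p^N\psi=h$ everywhere in the viscosity sense. Integration by parts gives
$$\int_{\mathbb R^n} h=-(p-2)(n-1)\,|\mathbb S^{n-1}|\int_0^\infty\Psi'(s)s^{n-2}\,ds\ne0 .$$
Multiplying $\psi$ by a real constant, we may assume $\int h=1$.

Let $\tilde h$ be the $\mathbb Z^n$-periodization of $h$. For each unit vector $\nu$, let $\Xi(\nu,\cdot)$ be the periodic, mean-zero solution of
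$$\Delta_y\Xi+(p-2)\langle D_y^2\Xi\,\nu,\nu\rangle=\tilde h-1 .\tag{5.1}$$
Since $|z|^2+(p-2)\langle z,\nu\rangle^2\ge\min(1,p-1)|z|^2$, Fourier series show that $\Xi$ exists and is smooth in $(\nu,y)$.

**The radial profile.** Take $A$ and $S$ from Section 4; their definition does not involve the dimension. Now put
$$V(r)=\int_0^rs^{-n/(p-1)}S(s)\,ds,\qquad \Lambda=(p-1)AV' .$$
Regarding these as radial functions, we have
$$\Delta_p^NV=(p-1)V''+\frac{n-1}rV'=\Lambda-\frac{V'}r .\tag{5.2}$$
By (4.1), $|D^m\Lambda|\le r^{-C_m}V'$ for $r\le1/2$. Also $V'(s)\asymp V'(r)$ for $|s-r|\le r^4$, so $V\ge cr^4V'$.

**The touching pair.** Let $\Lambda_k$ equal $\Lambda$ on the shell $2^{-k}<r<2^{1-k}$ and zero elsewhere. Its support is at distance at least $c2^{-k}$ from the boundary of that shell. Let $\varepsilon_k=2^{-Nk}$, where $N\ge5$ is chosen below. For large $k_0$, define on the closed ball of radius $\rho=2^{-k_0}$
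$$u(x)=\sum_{k>k_0}\sum_{z\in\mathbb Z^n}\varepsilon_k^2\Lambda_k(\varepsilon_kz)\,\psi\Big(\frac x{\varepsilon_k}-z\Big),\qquad f(x)=\sum_{k>k_0}\sum_{z\in\mathbb Z^n}\Lambda_k(\varepsilon_kz)\,h\Big(\frac x{\varepsilon_k}-z\Big),$$
$$v(x)=V(r)+\sum_{k>k_0}\varepsilon_k^2\Lambda_k(x)\,\Xi\Big(e_r,\frac x{\varepsilon_k}\Big).$$

The nonzero bumps have disjoint supports, each inside its own shell. Every derivative of $u$, $f$ and $v$ is bounded by a power of $1/r$ times $e^{-c/r^3}$. So all three functions are smooth and vanish to infinite order at $0$. In particular $u,f\in C_c^\infty(B_\rho)$, and $\Delta_p^Nu=f$, using $(\ast)$ at the origin.

On the $k$-th shell, write $\varepsilon=\varepsilon_k$. Let $O(\varepsilon)$ denote a quantity bounded by $r^{-C}\varepsilon$, with $C$ independent of $k$ and $N$. Then
$$f=\Lambda\,\tilde h(x/\varepsilon)+O(\varepsilon)V',\qquad Dv=V'\big(e_r+O(\varepsilon)\big),$$
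$$D^2v=D^2V+\Lambda\,D_y^2\Xi(e_r,x/\varepsilon)+O(\varepsilon)V',\qquad |D^2v|\le r^{-C}V' .$$
Choose $N$ large, and then $k_0$ large. Then $Dv\ne0$ off the origin, and (5.1) and (5.2) give
$$\Delta_p^Nv=\Lambda-\frac{V'}r+\Lambda\big(\tilde h(x/\varepsilon)-1\big)+O(\varepsilon)V'=f-\frac{V'}r+O(\varepsilon)V'\le f .$$
At the origin the inequality holds by $(\ast)$.

Finally,
$$|u|+|v-V|\le C\varepsilon^2r^{-4}V'\le C\varepsilon^2r^{-8}V\le V/2$$
for large $k_0$. Thus $u\le v$ and $u(0)=v(0)=0$, while $u=0<V(\rho)=v$ on $\partial B_\rho$. After rescaling to $B$, the function $u\in C_c^\infty(B)$ solves (D), and Lemma 4 gives a continuum of other solutions. ∎

## References

[A] G. Aronsson, On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$, *Manuscripta Math.* 47 (1984).

[AS] S. N. Armstrong, C. K. Smart, A finite difference approach to the infinity Laplace equation and tug-of-war games, *Trans. Amer. Math. Soc.* 364 (2012); arXiv:0906.2871.

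[CC] L. A. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.

[CDDM] F. Charro, G. De Philippis, A. Di Castro, D. Máximo, On the Aleksandrov–Bakelman–Pucci estimate for the infinity Laplacian, arXiv:1108.0113.

[CEG] M. G. Crandall, L. C. Evans, R. F. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, *Calc. Var. PDE* 13 (2001).

[CIL] M. G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).

[E] L. C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, *Proc. Roy. Soc. Edinburgh A* 111 (1989).

[F] F. Fejne, On the comparison principle for a nonlocal infinity Laplacian, arXiv:2501.04506.

[J] R. Jensen, Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient, *Arch. Rational Mech. Anal.* 123 (1993).

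[JLM] P. Juutinen, P. Lindqvist, J. J. Manfredi, On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation, *SIAM J. Math. Anal.* 33 (2001).

[KMP] B. Kawohl, J. J. Manfredi, M. Parviainen, Solutions of nonlinear PDEs in the sense of averages, *J. Math. Pures Appl.* 97 (2012).

[KZZ] H. Koch, Y. R.-Y. Zhang, Y. Zhou, Some sharp Sobolev regularity for inhomogeneous ∞-Laplace equation in plane, arXiv:1806.01987.

[LS] Q. Liu, A. Schikorra, A game-tree approach to discrete infinity Laplacian with running costs, arXiv:1305.7372.

[LW] G. Lu, P. Wang, Inhomogeneous infinity Laplace equation, *Adv. Math.* 217 (2008).

[N] N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, *Ann. Scuola Norm. Sup. Pisa* 24 (1997).

[Na] J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954).

[PSSW] Y. Peres, O. Schramm, S. Sheffield, D. B. Wilson, Tug-of-war and the infinity Laplacian, *J. Amer. Math. Soc.* 22 (2009).

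[S] M. V. Safonov, Nonuniqueness for second-order elliptic equations with measurable coefficients, *SIAM J. Math. Anal.* 30 (1999).
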